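\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
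\newcommand{\dx}{\partial_x}
\title{Well-posedness for the Non-integrable Periodic Fifth Order KdV below $H^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the periodic fifth order KdV with arbitrary real coefficients is locally well-posed in $H^s$ for $s>1/11$. The best previous range was $s>1/2$. For all Hamiltonian coefficients we prove global well-posedness for $s\geq0$, and we show that this range is optimal outside of an explicit one-parameter family. For a second class of coefficients, which contains the Sawada--Kotera and Kaup--Kupershmidt equations, we obtain local well-posedness for $s>0$. The main tool is a frequency dependent gauge transform, built from a Riccati equation, that removes the entire quadratic nonlinearity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Cauchy problem
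\begin{equation}\label{eq}
\begin{cases}
u_t-\dx^5u+\alpha\dx(u^3)+\beta\dx(\dx u)^2+\gamma\dx(u\dx^2u)=0\\
u(x,0)=g\in H^s(\T),
\end{cases}
\end{equation}
with real coefficients and real data. Two combinations of the coefficients govern our results:
\[
\delta=\frac\gamma2-\beta,\qquad c_0=-3\alpha-\frac{\gamma^2}{5}.
\]
Smooth solutions conserve the mean and satisfy $\frac{d}{dt}\int u^2=-2\delta\int u_x^3$. When $\delta=0$ the equation is Hamiltonian.

The choice $(\alpha,\beta,\gamma)=(-10,5,10)$ gives the second flow of the KdV hierarchy. For this flow, Kappeler and Molnar \cite{KM} used Birkhoff coordinates to prove global well-posedness in $H^s(\T)$ for $s\geq0$ and ill-posedness below $L^2$. See \cite{BKV} for the real line.

Without integrability, the periodic problem was treated at high regularity by Tsugawa \cite{Ts}, and for $\delta=0$ by Kwak \cite{Kw} and Kato \cite{Ka}. For general coefficients, Kato and Tsugawa \cite{KT} proved unconditional well-posedness for $s\geq1$. McConnell \cite{Mc} combined differentiation-by-parts with Bourgain spaces to reach $s>35/64$, and $s>1/2$ under a conjectural $L^8$ Strichartz estimate. Shin \cite[Theorem B.1]{Sh} then proved the range $s>1/2$ outright, which is to our knowledge the best result available. These last two arguments are contractions after a spatial translation, and $s=1/2$ is their natural limit. Below it, even the integrable flow fails to be uniformly continuous on sets of fixed mean and $L^2$ norm \cite{KM}.

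For $s<1$ the nonlinearity need not be a distribution, so, as in \cite{KM}, solutions are understood as limits of smooth ones.

\begin{definition}
Equation \eqref{eq} is \emph{locally well-posed} in $H^s$ if for every $R_0$ there is a $T>0$ with the following property. Smooth data with $\|g\|_{H^s}\leq R_0$ have smooth solutions on $[-T,T]$, and the solution map extends to a continuous map from this ball of $H^s$ into $C([-T,T];H^s)$. It is \emph{globally well-posed} if every $T$ is allowed.
\end{definition}

Solutions in $C([-T,T];H^1)$ are unique by \cite[Theorem 1.1]{KT}, and the extension is unique by density. None of the following results restricts the size or the mean of the data.

\begin{theorem}\label{thm:general}
Let $\alpha,\beta,\gamma\in\R$ and $s>1/11$. Then \eqref{eq} is locally well-posed in $H^s(\T)$.
\end{theorem}

In the Hamiltonian case we reach the range that is known for the integrable flow.

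\begin{theorem}\label{thm:ham}
Let $\alpha\in\R$ and $\gamma=2\beta$. Then \eqref{eq} is globally well-posed in $H^s(\T)$ for every $s\geq0$. If in addition $15\alpha+\gamma^2\neq0$, then it is not locally well-posed in $H^s(\T)$ for any $s<0$.
\end{theorem}

The next theorem covers the Sawada--Kotera equation $(-\frac53,0,-5)$ and the Kaup--Kupershmidt equation $(-\frac{20}3,-\frac{15}2,-10)$, together with their non-integrable deformations in $\beta$.

\begin{theorem}\label{thm:sk}
Let $\beta\in\R$, $15\alpha+\gamma^2=0$, and $s>0$. Then \eqref{eq} is locally well-posed in $H^s(\T)$.
\end{theorem}

The proof has two parts. First, in place of repeated differentiation-by-parts on the quadratic terms, we use a closed formula. For each frequency $n$ we solve a Riccati equation $v_x+\lambda v+cv^2=u$, where $\lambda/(in)$ is a primitive cube root of unity, and replace $\widehat u(n)$ by a multiple of the $n$th Fourier coefficient of $\exp(\mu\dx^{-1}v)$. The Riccati equation is Gardner's transformation \cite{MGK}, and it removes the $high\times high\to low$ losses. The exponential is modelled on Tao's gauge for the Benjamin--Ono equation \cite{Tao}, and it removes the $low\times high\to high$ losses. A different gauge that sums normal form corrections was found for KdV on $\R$ in \cite{CCR}. After our transform, one differentiation-by-parts \cite{Sha,BIT} suffices.

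Second, the resonant terms shift the frequency of the $n$th mode by an amount that is unbounded in $n$ when $s<1/2$. Following the treatment of the modified KdV by Takaoka and Tsutsumi \cite{TT} and by Nakanishi, Takaoka and Tsutsumi \cite{NTT}, we build the initial value of this shift into the Bourgain space. Its later variation is bounded if the remainder gains about one derivative. When $\delta=0$ the shift of a mode depends only on the size of that mode. The gain is then needed only in $\ell^\infty_n$, where it follows from the $L^4$ Strichartz estimate with no loss. This is why we reach $L^2$. The constant $c_0$, and cancellations related to those of Section \ref{sec:quartic}, already appear in \cite{Mc,KT}.

\begin{remark}
We do not decide whether $L^2$ well-posedness holds for all coefficients. The range $0\leq s\leq1/11$ remains open when $\delta c_0\neq0$, as does $s=0$ when $c_0=0\neq\delta$. The exponent $1/11$ comes from the single interaction \eqref{critical}, in which three waves of frequency $N^{4/5}$ couple neighbouring modes near $N$ with strength $|\delta c_0|N^{-3/5}$. We do not prove that it causes ill-posedness.
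\end{remark}

Section \ref{sec:not} introduces the function spaces, and Section \ref{sec:sym} describes the frequencies at which the phase is small. Section \ref{sec:red} constructs the gauge and derives the equation we solve. Section \ref{sec:duh} contains the estimates and the contraction argument, and Section \ref{sec:ill} proves ill-posedness.

\section{Notation \& Background}\label{sec:not}
We give $\T=\R/2\pi\mathbb Z$ the normalized measure. We write $f_n$ for Fourier coefficients, $[f]=f_0$ for the mean, and $\widehat f(\tau,n)$ for the space-time Fourier transform. Let $D=-i\dx$ and $\jb k=(1+k^2)^{1/2}$, and let $\dx^{-1}$ have symbol $(ik)^{-1}\one_{k\ne0}$. In a multilinear expression with inputs $n_1,\dots,n_k$ and output $n=n_1+\dots+n_k$, we put $N=|n|$, let $N_1\geq N_2\geq\cdots$ be the rearrangement of $|n|,|n_1|,\dots,|n_k|$, and set
\[
\Phi_k=n^5-n_1^5-\dots-n_k^5 .
\]
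Constants may always depend on $\alpha,\beta,\gamma$.

Define $\|f\|_{\cW}=\|\widehat f\|_{\ell^1_nL^1_\tau}$ and $\|f\|_{\cA}=\|\widehat f\|_{\ell^2_nL^1_\tau}$, allowing finite measures in $\tau$. Then $\cW\subset L^\infty_{t,x}$ is an algebra, $\cW\cdot\cA\subset\cA\subset C_tL^2_x$, and $\jb D^{-3/4}\cA\subset\cW$.

Fix $0<\epsilon<1/100$ and $C_0\geq1$, and put $b=\frac12+\epsilon$ and $b'=\frac12-2\epsilon$. A real odd sequence $\omega$ is \emph{admissible} if $|\omega_n-n^5|\leq C_0\jb n^3$. For such $\omega$ let
\[
\|f\|_{X^{s,b}_\omega}=\|\jb n^s\jb{\tau-\omega_n}^b\widehat f\|_{\ell^2_nL^2_\tau}.
\]
Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$. For $T\leq1$ we have, by \cite[Lemma 2.1]{GTV},
\begin{equation}\label{linear}
\|\chi(t)e^{it\omega}f\|_{X^{s,b}_\omega}\lesssim\|f\|_{H^s},\qquad
\Big\|\chi(t/T)\int_0^te^{i(t-t')\omega}F\,dt'\Big\|_{X^{s,b}_\omega}\lesssim T^\epsilon\|F\|_{X^{s,-b'}_\omega}.
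\end{equation}

Only the gauged unknown will lie in a Bourgain space. To accommodate the solution itself, put $\Lambda(\tau,n)=(|\tau-n^5|-C_0\jb n^3)_+$ and, for a parameter $0<\eta\leq1$,
\begin{gather*}
\|f\|_{\cM}=\|\jb n^{-1}\Lambda^{1/2}\widehat f\|_{\ell^2_nL^2_\tau},\qquad
\|f\|_{\cY}=\|\jb D^{3/4}f\|_{\cA\cap L^2_{t,x}}+\eta\|f\|_{\cM},\\
\|f\|_{\cU}=\inf\Big\{\|f^0\|_{\cY}+\sum_{j\geq1}\|f^j\|_{X^{0,b}_{\omega^j}}\ :\ f=\sum_{j\geq0}f^j,\ \omega^j\text{ admissible}\Big\}.
\end{gather*}
Let $\cU^s=\jb D^{-s}\cU$. These are all \emph{lattice norms}, meaning that they are monotone in $|\widehat f|$.

\begin{lemma}\label{lem:str}
For $\varphi=\varphi(t)$ and admissible $\omega$, with constants independent of $\eta$ and $\omega$,
\begin{gather}
\|f\|_{\cA}+\|f\|_{L^2\cap L^4}+\eta\|f\|_{\cM}\lesssim\|f\|_{\cU},\qquad
\|\varphi f\|_{L^4}\lesssim\|\varphi\|_{H^{1/3}}\|f\|_{\cU},\label{L4}\\
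\|f\|_{L^6}\lesssim\|f\|_{\cU^\epsilon},\qquad \|f\|_{L^6}\lesssim\|f\|_{X^{7\epsilon,b'}_\omega}.\label{L6}
\end{gather}
\end{lemma}
\begin{proof}
Since $\cY\subset L^2\cap L^\infty$ and $\Lambda\leq|\tau-\omega_n|$, we need only prove the Lebesgue bounds for Bourgain spaces. Consider frequencies in $[K,2K]$. For fixed $k$, $\tau$ and $L\geq1$, convexity of $n^5$ shows that the number of $n$ with $n,k-n\in[K,2K]$ and $|\omega_n+\omega_{k-n}-\tau|\leq L$ is
\[
O\big(\min(K,1+L^{1/2}K^{-3/2})\big)=O(L^{1/5}).
\]
As in \cite{Bo}, Cauchy--Schwarz gives $\|f^1f^2\|_{L^2}\lesssim L_1^{1/2}L_2^{1/10}\|f^1\|_{L^2}\|f^2\|_{L^2}$ for pieces with modulations $L_1\leq L_2$. Summing and using the Littlewood--Paley inequality yields $X^{0,1/3}_\omega\subset L^4$. Since $H^{1/3}\cdot H^b\subset H^{1/3}$, this proves \eqref{L4}.

Bourgain and Demeter \cite[Theorem 2.2]{BD} proved the following. If $\Xi$ is a $K^{-1}$-separated subset of a compact $C^2$ plane curve with non-vanishing curvature, then the $L^6$ average of $\sum_{\xi\in\Xi}a_\xi e^{i\xi\cdot x}$ over a ball of radius $\gtrsim K^2$ is $O_{\epsilon}(K^{\epsilon/2}\|a\|_{\ell^2})$. Applied to the curve $(\xi,\xi^5)$, $1\leq\xi\leq2$, this bounds the $L^6$ average of $\sum_{K\leq n\leq2K}a_ne^{i(nx+n^5t)}$ over $\T\times I$ whenever $|I|=K^{-3}$. Expanding $e^{i(t-t_0)(\omega_n-n^5)}$ in a Taylor series about $t_0\in I$, we may replace $n^5$ by $\omega_n$. Summation over $I$ and $K$ and the usual transference give $X^{\epsilon,b}_\omega\subset L^6$. Interpolation with $X^{1/3,1/3}_\omega\subset L^6$ gives the last bound.
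\end{proof}

Our nonlinear maps will be \emph{series} $F=\sum_{k\geq1}F^{(k)}$ of symmetric multilinear Fourier multipliers in $x$. The \emph{majorant} $F^\sharp$ is obtained by replacing each symbol by its modulus. We write $f\preceq f'$ if $|\widehat f|\leq\widehat{f'}$, and we let $\mathbb B^s_R$ be the set of $u$ with $\widehat u\geq0$ and $\|u\|_{\cU^s}\leq R$. A \emph{weight} is an even Fourier multiplier $\fm\geq1$ that is non-decreasing in $|n|$ and satisfies $\fm(2n)\leq C_\fm\fm(n)$. The next lemma reduces all difference and higher regularity estimates to bounds on majorants.

\begin{lemma}\label{lem:maj}
Let $\|\cdot\|_E$ be a lattice norm, and suppose that $\|F^\sharp(u)\|_E\leq M$ on $\mathbb B^s_{4R}$. If $\|u\|_{\cU^s},\|u'\|_{\cU^s}\leq R$, then
\[
\|\fm(F(u)-F(u'))\|_E\lesssim_{R,C_\fm}M\big(\|\fm(u-u')\|_{\cU^s}+(\|\fm u\|_{\cU^s}+\|\fm u'\|_{\cU^s})\|u-u'\|_{\cU^s}\big).
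\]
\end{lemma}
\begin{proof}
By homogeneity, $\|F^{(k)\sharp}\|_E\leq(3/4)^kM$ on $\mathbb B^s_{3R}$. Let $\widehat{f}=|\widehat u|+|\widehat{u'}|$ and $f^1,f^2\in\mathbb B^s_{R/2}$. Expanding $F^{(k)\sharp}(f+f^1+f^2)$ and keeping one term gives the same bound for $F^{(k)\sharp}(f^1,f,\dots,f)$ and for $F^{(k)\sharp}(f^1,f^2,f,\dots,f)$. These expressions are linear in $f^1$ and $f^2$. Now telescope $F^{(k)}(u)-F^{(k)}(u')$, use $\fm(n)\lesssim k^{C}\max_i\fm(n_i)$, and sum in $k$.
\end{proof}

\section{Symbol Analysis}\label{sec:sym}
With $\sigma(n_1,n_2)=n_1^2+n_1n_2+n_2^2$ and $j_i=n-n_i$, we have
\begin{equation}\label{factor}
\Phi_2=5nn_1n_2\,\sigma(n_1,n_2),\qquad \Phi_3=\tfrac52j_1j_2j_3(n^2+n_1^2+n_2^2+n_3^2).
\end{equation}
In particular $|\Phi_2|\sim N_1^4N_3$. A triple $(n_1,n_2,n_3)$ is \emph{paired} if two of its entries cancel, that is, if $j_1j_2j_3=0$.

\begin{lemma}\label{lem:three}
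For an unpaired triple, let $j_a,j_b$ be the two smallest of the $j_i$ in modulus. Then $|\Phi_3|\gtrsim N_1^3|j_aj_b|$. If $N_4<N_1/2$, then $|\Phi_3|\gtrsim N_1^4\min_i|j_i|$. Moreover, for $q\in\{2,\infty\}$, summing over unpaired triples,
\begin{equation}\label{conv}
\Big\|\sum_{n_1+n_2+n_3=n}\frac{|f_{n_1}f'_{n_2}f''_{n_3}|}{|j_aj_b|}\Big\|_{\ell^q_n}\lesssim\|f\|_{\ell^q}\|f'\|_{\ell^2}\|f''\|_{\ell^2}.
\end{equation}
\end{lemma}
\begin{proof}
Since $j_1+j_2+j_3=2n$, the largest $|j_i|$ is $\gtrsim N_1$. If two of the $|j_i|$ are at most $N_1/10$, then all four moduli are within $N_1/5$ of $N$, so $N_4\geq N_1/2$. This gives the first two claims. For \eqref{conv}, apply Cauchy--Schwarz in $(j_a,j_b)$.
\end{proof}

For four inputs we put $n_0=-n$, so that the five frequencies sum to zero. We fix a small absolute constant $\kappa$, and then a constant $\kappa'$ that is small in terms of $\kappa$.

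\begin{proposition}\label{prop:five}
Suppose $n\neq0$ and $|\Phi_4|\leq\kappa'N_1^4$. After relabelling $n_1,\dots,n_4$, one of the following holds.
\begin{itemize}
\item[I)] Two of the five frequencies are $N_1$ and $-N_1$. The other three either all have modulus at most $N_1/2$, or include a zero.
\item[II)] Every non-zero frequency has modulus $\gtrsim N$.
\item[III)] $|n_1|,|n_2|,|n_3|\gtrsim N$ and $|\sum_{i=0}^3n_i^{-1}|\lesssim|n_4|N^{-2}$.
\item[IV)] $K:=|n_1|\sim|n_2|$ and $k:=|n_3|$ satisfy $k\leq|n_2|\leq K<\kappa N$, and $j=n_1+n_2+n_3$ satisfies $1\leq|j|\sim K^4k/N^4$.
\end{itemize}
In III and IV no frequency vanishes and no two cancel.
\end{proposition}
\begin{proof}
If two frequencies cancel, choose such a pair of largest modulus. Then $\Phi_4$ is, up to sign, the phase $\Phi_2$ of the other three, and \eqref{factor} gives I. If no two cancel but one vanishes, Lemma \ref{lem:three} gives II.

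In the remaining case $N_3\sim N_4$. Indeed, if $N_4\ll N_3$, then \eqref{factor} applied to the three largest frequencies gives $|\Phi_4|\sim N_1^4N_3$.

Suppose $N_3\geq\kappa N$. If $N_5\geq N/2$ we have II. Otherwise the smallest frequency is an input, say $n_4$, and $N_3\sim N_4\sim N$. Add $n_4$ to the largest frequency. This produces four numbers $m_i$ with sum zero. If $e_l$ are their elementary symmetric functions, then
\[
\sum m_i^5=-5e_2e_3,\qquad \sum m_i^{-1}=e_3/e_4,\qquad |e_2|\sim N_1^2,\qquad|e_4|\sim N_1^2N^2 .
\]
Since $|\sum m_i^5|\lesssim|\Phi_4|+N_1^4|n_4|\lesssim N_1^4|n_4|$, we get $|\sum m_i^{-1}|\lesssim|n_4|N^{-2}$. The shift changed this sum by $O(|n_4|N_1^{-2})$, so III holds.

Suppose $N_3<\kappa N$. Label the large input $n_4=n-j$. Since $j\neq0$, we have $|n^5-n_4^5|\sim N^4|j|$, and hence
\[
N^4|j|\sim|n_1^5+n_2^5+n_3^5|\lesssim K^4(k+|j|).
\]
Thus $|j|\ll k$. The middle term is then comparable to $K^4k$, which is IV.
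\end{proof}

\section{Reductions}\label{sec:red}
Write \eqref{eq} as $u_t=\cV(u)$, and put $\widetilde\cV(u)=\cV(u)-c_0\|u\|_{L^2}^2u_x$. The equations $u_t=\cV(u)$ and $\tilde u_t=\widetilde\cV(\tilde u)$ are related by
\begin{equation}\label{transl}
u(x,t)=\tilde u\Big(x+c_0\int_0^t\|\tilde u(t')\|_{L^2}^2\,dt',\,t\Big).
\end{equation}
This map is continuous on $C([-T,T];H^s)$ for $s\geq0$.

Fix $R$ and a frequency threshold $N_*$ that is large in terms of $R$ and $C_0$. Constants may depend on $R$ and $C_0$, but they do not depend on $N_*$ or $\eta$ unless we say so. For a series $F$, possibly depending on $n$, we write $F=O_h(N^d)$ if
\[
F^\sharp(u)\preceq N^d(u+\dots+u^h)\,w\quad\text{for all }u\in\mathbb B^0_R,
\]
where $\widehat w\geq0$, $\|w\|_\cW\lesssim1$, and $w$ depends on $n$ only through its dyadic size. When $h=0$ the bracket is replaced by $1$. For a single coefficient $F_n$, the bound refers to the $n$th coefficient of the right side. Both $h$ and $d$ add under multiplication. Only the bound on $\|u\|_\cA$ is used in this section, so all series also converge for time-independent $u$ with $\|u\|_{L^2}\leq R$.

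Put $C_1=80C_0$, and for four inputs define
\[
m_*=\frac{|\Phi_4|^{1/2}}{NN_1}\,\one_{|\Phi_4|\geq C_1N_1^3}\sum_{i=1}^4\Big(\frac1{\jb{n_i}}+\frac1{\jb{n-n_i}}\Big).
\]
This section is devoted to the proof of the following normal form.

\begin{lemma}\label{lem:nf}
There are series $\zeta(u)=u+F(u)$ and $\cR(u)$, which preserve reality and have $F_0=\cR_0=0$, such that for real $u\in H^{20}$ with $\|u\|_{L^2}\leq R$,
\begin{equation}\label{nf}
d\zeta_n(u)\,\widetilde\cV(u)=i\big(n^5+\gamma[u]n^3+\Omega_n(u)\big)\zeta_n(u)+\cR_n(u).
\end{equation}
Here $\Omega_n(u)=\one_{|n|\geq N_*}\,n\sum_k\theta_n(k)|u_k|^2$. The numbers $\theta_n(0)$ and $\theta_n(\pm n)$ are real constants independent of $n$, and
\begin{equation}\label{theta}
\theta_n(k)=\frac{4\delta^2}5\,\frac{k^4}{n^4+n^2k^2+k^4}\qquad(k\neq0,\pm n).
\end{equation}
For $|n|<N_*$ we have $\cR_n=O_3(1)$, with a constant depending on $N_*$. For $|n|\geq N_*$,
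\[
\cR_n=O_4(N^{-1})+\cR^1_n+\cR^2_n+\cR^3_n,
\]
where
\begin{itemize}
\item[I)] $\cR^1=3\cB(\mathcal E,y,y)$. Here $\cB$ is supported on unpaired triples and has symbol $O(N/|\Phi_3|)$, while $y=O_1(1)$ and $\mathcal E_k=O_3(N+|k|)$.
\item[II)] $\cR^2$ is quartic with symbol $O(m_*)$.
\item[III)] $\cR^3$ is quartic with symbol $O\big(|\delta c_0|N^{-(3+17r)/5}\prod_{i=1}^4\jb{n_i}^r\big)$ for every $r\in[0,1]$.
\end{itemize}
\end{lemma}

Until the last step, $\partial_t$ denotes differentiation along $\cV$, and $\cD=\partial_t-\dx^5+\gamma[u]\dx^3$. The quadratic part of $\cV$ has symbol
\[
X(n_1,n_2)=i(n_1+n_2)\big(\tfrac\gamma2\sigma-\delta n_1n_2\big).
\]
When $n_1n_2\neq0$ we have $X=i\Phi_2B$, where
\[
B(n_1,n_2)=\frac{\gamma}{10n_1n_2}-\frac{\delta}{5\sigma(n_1,n_2)}.
\]
We set $B=0$ when $n_1n_2=0$.

\subsection{The Gardner Variable}
For $|n|\geq N_*/100$ put
\[
c=\frac{\gamma-\beta}5,\qquad\nu=in,\qquad\lambda=\nu e^{2\pi i\operatorname{sgn}(n)/3},\qquad\mu=-\frac{\gamma\lambda}{5\nu},\qquad S=(\dx+\lambda)^{-1}.
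\]
Then $\lambda^2+\lambda\nu+\nu^2=0$, and $|\lambda+ik|\sim N+|k|$ for real $k$. We solve
\begin{equation}\label{ric}
v_x+\lambda v+cv^2=u
\end{equation}
by iterating $v=Su-cS(v^2)$. The operator $S$ has norm $O(N^{-1/2})$ from $\cA$ to $\cW$, and norm $O(N^{-1})$ on $\cW$. Hence the majorant series converges, and substituting it back into the equation gives
\begin{equation}\label{vb}
\begin{gathered}
v=O_0(N^{-1/2}),\qquad\lambda v,\ v_x=O_1(1),\\
\lambda(v-Su)\text{ and }\dx(v-Su)\text{ are both }O_2(N^{-2})\text{ and }O_1(N^{-3/2}).
\end{gathered}
\end{equation}
Let $h=\lambda+2cv$ and $L=\dx+h$. The inverse $L^{-1}=\sum_{l\geq0}(-2cSv)^lS$ exists by \eqref{vb}.

\begin{lemma}\label{lem:v}
We have $v_t=\dx^5v+\dx J+\cN$, where
\begin{align*}
J&=G+\delta\big((u^2)_x-hu^2\big)+SE,\qquad\cN=-2cS(vL^{-1}\dx E),\\
G&=-5c\lambda(2vv_{xx}+v_x^2)-10c^2(v^2v_{xx}+vv_x^2)+10c^2\lambda^2v^3+15c^3\lambda v^4+6c^4v^5,\\
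E&=\delta\lambda^2u^2+\big(\tfrac{10}3c\delta-\alpha-10c^2\big)u^3 .
\end{align*}
Moreover, for $|k|\leq N$,
\begin{equation}\label{low}
\cD(u-cv^2)_k=\widetilde X(u,u)_k+O_3(N).
\end{equation}
The symbol $\widetilde X$ is $O(N^3)$. It vanishes if $n_1n_2=0$, and otherwise equals $i\Phi_2(B-B_\lambda)$, where $B_\lambda=-c(\lambda+in_1)^{-1}(\lambda+in_2)^{-1}$.
\end{lemma}
\begin{proof}
By \eqref{ric}, $Lv_t=u_t$, $Lv_x=u_x$, and $2h_x+h^2=\lambda^2+4cu$. Hence, for any $f$,
\[
L\dx(f_x-hf)=f_{xxx}-(\lambda^2+4cu)f_x-2cu_xf .
\]
For $f=u_{xx}-3cu^2+\lambda^2u$, expanding gives $f_x-hf=\dx^4v+G-\lambda^4v$. This choice and the choice $f=u^2$ yield
\begin{align*}
L\dx(\dx^4v+G)&=\dx^5u-5c\,\dx(2uu_{xx}+u_x^2)+10c^2\dx(u^3),\\
L\dx\big((u^2)_x-hu^2\big)&=\dx^3(u^2)-\lambda^2\dx(u^2)-\tfrac{10}3c\,\dx(u^3).
\end{align*}
The first line, plus $\delta$ times the second, plus $\dx E$, equals $\cV(u)$. Since $L^{-1}=S-2cSvL^{-1}$, the equation for $v$ follows. By \eqref{vb},
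\begin{equation}\label{N3}
\cN-\cN^{(3)}\text{ is both }O_4(N^{-2})\text{ and }O_3(N^{-3/2}),\qquad
\cN^{(3)}=-2c\delta\lambda^2S\big(Su\cdot S\dx(u^2)\big)=O_3(1).
\end{equation}

Next, $u-cv^2=(\dx+\lambda)v$, so $(\partial_t-\dx^5)(u-cv^2)=(\dx+\lambda)(\dx J+\cN)$. The identities
\begin{equation}\label{parts}
v^lv_{xx}=\dx(v^lv_x)-lv^{l-1}v_x^2,\qquad (l+1)v^lv_x=\dx(v^{l+1})
\end{equation}
move all second derivatives in $J$ outside, where they cost a factor $N$ at frequencies $|k|\leq N$. By \eqref{vb}, at those frequencies $J$ is a quadratic term with symbol $O(N)$, plus $O_3(N^{-1})$. The resulting quadratic part of $(\partial_t-\dx^5)(u-cv^2)$ is $O(N^3)$, and it must have symbol $X-i\Phi_2B_\lambda$. Its terms with a zero input sum to $-\gamma[u]\dx^3u$. These cancel against $\gamma[u]\dx^3(u-cv^2)$ up to $O_2(N)$.
\end{proof}

\subsection{The Exponential Gauge}
Let $W=\dx^{-1}v$, $V=W_x=v-[v]$, and $\cI(f)=\int_\T e^{-inx+\mu W}f\,dx$. Define
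\begin{equation}\label{z}
z_n=\nu(\nu+\lambda)\Big(\frac{e^{\mu W}-1}{\mu}\Big)_n=(\nu+\lambda)\,\cI(V),
\end{equation}
where the quotient means $W$ if $\mu=0$. Let $\psi$ have coefficients $\psi_k=\gamma u_k/(5nk)$ for $k\neq0$, and mean zero. We have $W=O_0(N^{-1})$ and $W=O_1(N^{-1})$. Also
\[
\frac{\mu}{ik(\lambda+ik)}=\frac{\gamma}{5nk}+O(N^{-2}),\qquad\frac{\nu+\lambda}{\lambda+i(n-k)}=1+O(|k|/N).
\]
With \eqref{vb}, these give
\begin{equation}\label{zexp}
\begin{gathered}
e^{\mu W}=1+\psi+O_1(N^{-2}),\qquad z_n-u_n=O_1(N^{-1}),\\
z_n=(u+\psi u)_n+O_2(N^{-2})=u_n+B(u,u)_n+O_2(N^{-2}).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:z}
We have $\cD z_n=O_3(N)$ and
\begin{equation}\label{zeq}
\cD z_n=\big((1+\psi)\cT\big)_n+\mathcal P_n+O_4(N^{-1}).
\end{equation}
Here $\cT$ is cubic, with a symmetric symbol $C(k_1,k_2,k_3)$ that depends on the parameter $n$. Once it is prescribed which of the $k_i$ and $k_i+k_l$ vanish, $C$ agrees with a rational function whose derivatives of order $a$ are $O(N^{1-a})$ on $\R^3$, for $a=0,1,2$. The term $\mathcal P$ is quartic. Its symbol vanishes if $j=n_1+n_2+n_3$ is zero, and otherwise equals
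\begin{equation}\label{P}
P=\frac{2c\delta\mu}{3j}\sum_{r=1}^3\frac{\lambda n_r}{\lambda^2+n_r^2}+O(N^{-1}).
\end{equation}
\end{lemma}
\begin{proof}
We have $\dx^5e^{\mu W}=\mu e^{\mu W}(\dx^5W+\mu H)$, where
\[
H=\tfrac52\dx(2VV_{xx}+V_x^2)+\mu(10V^2V_{xx}+15VV_x^2)+10\mu^2V^3V_x+\mu^3V^5 .
\]
Lemma \ref{lem:v} therefore gives
\begin{equation}\label{zraw}
(\partial_t-\nu^5)z_n=\nu(\nu+\lambda)\,\cI\big(J-\mu H-[J]+\dx^{-1}\cN\big).
\end{equation}
Integration by parts yields the rules
\[
\cI(\dx f)=\cI\big((\nu-\mu V)f\big),\qquad(\nu+\lambda)\cI(Sf)=\cI(f+\mu VSf).
\]

Call a \emph{standard term} of degree $k$ a product of $k$ factors from $\{u,v_x,\lambda v\}$, at most three of which differ from $\lambda v$, with a coefficient $O(N^{7-2k})$. We allow subproducts to be replaced by their means, or to be acted on by $\lambda S$. By \eqref{parts} and the two rules, $\nu(\nu+\lambda)\cI(J-\mu H)$ is $\cI$ of a finite sum of standard terms. The size of the coefficients follows from homogeneity, with weight $1$ for $v,\nu,\lambda,\dx$ and weight $2$ for $u$.

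The terms of degree two are found by replacing $\dx$ by $\nu$, and $S$ by $(\nu+\lambda)^{-1}$, when they act on a whole quadratic expression. We use $2vv_{xx}+v_x^2=\dx^2(v^2)-v_x^2$, and that $u^2=v_x^2+\lambda\dx(v^2)+\lambda^2v^2$ up to higher degree. The quadratic part of $J-\mu H$ becomes
\[
-\big(5c\lambda+\tfrac52\mu\nu\big)(\nu^2v^2-v_x^2)+\frac{\delta\nu^2}{\nu+\lambda}\big(v_x^2+\lambda(\nu+\lambda)v^2\big)+5\mu\nu^3[v]V .
\]
By our choice of parameters, $5c\lambda+\frac52\mu\nu=\delta\lambda$ and $\nu^2/(\nu+\lambda)=-\lambda$. So the first two terms cancel. Since $\lambda[v]=[u]-c[v^2]$, the third term and the term $-[J]$ contribute to \eqref{zraw} exactly
\begin{equation}\label{means}
-\gamma[u]\nu^3z_n+\big(\gamma c\nu^3[v^2]-\mu[J]\big)z_n .
\end{equation}
The first of these is absorbed by $\cD$. By \eqref{z}, the second is $\cI$ of standard terms of degree at least three. Finally,
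\[
\nu\,\cI(\dx^{-1}\cN)=\cI(\cN)-[\cN]\,\cI(1)+\mu\,\cI(V\dx^{-1}\cN),\qquad \cI(1)=\frac{\mu z_n}{\nu(\nu+\lambda)}.
\]

By \eqref{vb}, standard terms of degree at least three are $O_3(N)$, and those of degree at least four are $O_4(N^{-1})$. In degree three we replace $v$ by $Su$, at a cost of $O_4(N^{-1})$. Let $\cT$ be the sum of the resulting cubic terms and $(\nu+\lambda)\cN^{(3)}$, and let
\[
\mathcal P_n=\mu(\nu+\lambda)\big((Su-[Su])\,\dx^{-1}\cN^{(3)}\big)_n .
\]
Then \eqref{vb}, \eqref{N3} and \eqref{zexp} give $\cD z_n=O_3(N)$ and \eqref{zeq}.

The symbol $C$ is a finite combination, with coefficients $O(N)$, of products of factors $\lambda/(\lambda+ik)$ and $ik/(\lambda+ik)$, where $k$ is a partial sum of the $k_i$. The means add factors $\one_{k_i=0}$ and $\one_{k_i+k_l=0}$. This proves the claim about $C$. For $jn_4\neq0$, the symbol of $\mathcal P$ is
\[
\frac{\mu}{ij}\cdot\frac{\nu+\lambda}{\lambda+i(n-j)}\cdot\frac{-2c\delta\lambda^2}{3(\lambda+ij)}\sum_{r=1}^3\frac{i(j-n_r)}{(\lambda+in_r)(\lambda+i(j-n_r))}.
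\]
Setting $j=0$ everywhere except in the first factor costs $O(N^{-1})$ and gives \eqref{P}. When $n_4=0$, both sides of \eqref{P} are $O(N^{-1})$.
\end{proof}

Let $C^\circ$ be the rational function that agrees with $C$ when no $k_i$ or $k_i+k_l$ vanishes. Split $\cT=\cT^p+\cT^u$ into paired and unpaired triples, and write
\[
\cT^p=\sum_{l,k}r(l,k)\,u_ku_{-k}u_le^{ilx}.
\]
Here $r=O(N)$ is even in $k$, and $r(l,k)=3C(l,k,-k)$ for $k\neq\pm l$.

\begin{lemma}\label{lem:res}
We have $r(n,k)=in(c_0+\theta_n(k))$, with $\theta_n$ as in Lemma \ref{lem:nf}, and
\begin{equation}\label{Cstar}
3C^\circ(n,0,0)+\gamma c\nu^3\lambda^{-2}=ic_0n .
\end{equation}
\end{lemma}
\begin{proof}
Expand $z=u+B'(u,u)+B''(u,u,u)+\cdots$. Since $\cD z$ has no quadratic part, $B'=B$ wherever $\Phi_2\neq0$. The cubic part of $\cD z_n$ is $\cT_n$. It is also the $n$th coefficient of
\[
-\alpha\dx(u^3)+2B'(u,X(u,u))+\gamma[u]\dx^3B'(u,u),
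\]
plus a term with symbol $-i\Phi_3B''$, which vanishes on paired triples.

For $k=0$ the two terms containing $B'$ cancel, so $r(n,0)=-3i\alpha n$. The coefficient of $u_n^2u_{-n}$ is $-3i\alpha n+2B(-n,2n)X(n,n)$, which is a fixed real multiple of $in$. For all other $k$, $r(n,k)+3i\alpha n$ is the even part in $k$ of
\[
4B(-k,n+k)X(n,k)=-\frac{4i}5\Big(\frac{\gamma^2\sigma}{4k}+\frac{\gamma\delta k}2-\delta^2n\frac{k(n+k)}\sigma\Big),\qquad\sigma=\sigma(n,k).
\]
This gives \eqref{theta}.

For these $k$, the only terms of $\cT$ that contain a mean and contribute to $r(n,k)$ are those of \eqref{means}. The quadratic part of $[J]$ is $5c\lambda[(Su)_x^2]$, so
\[
r(n,k)=3C^\circ(n,k,-k)+\frac{\gamma c\nu^3-5c\mu\lambda k^2}{\lambda^2+k^2}.
\]
Comparing with \eqref{theta} gives an identity between rational functions of $k$. Its value at $k=0$ is \eqref{Cstar}.
\end{proof}

\subsection{Differentiation-by-Parts}
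Let $|n|\geq N_*$. Call a quartic symbol \emph{harmless} if it is $O(N^{-1}+m_*)$. The following two facts are immediate.
\begin{itemize}
\item[(H1)] Where $|\Phi_4|\geq\kappa'N_1^4$, the symbols $\jb{n_i}^{-1}$ and $\jb{n-n_i}^{-1}$ are harmless.
\item[(H2)] Where $|\Phi_4|\leq N_1^4$, the symbols $|\Phi_4|N_1^{-4}\jb{n-n_i}^{-1}$ are harmless.
\end{itemize}

Let $\cC$ and $\cB$ be the trilinear operators with symbols $C$ and $C/(i\Phi_3)$, restricted to unpaired triples. With $v$ the solution of \eqref{ric} attached to $n$, define
\[
y_k=\begin{cases}z_k&|k|\geq N/100\\(u-cv^2)_k&|k|<N/100,\end{cases}
\qquad\qquad\zeta_n=z_n+\cB(y,y,y)_n .
\]
Here $z_k$ is built with the parameters attached to $k$. We sum the bounds \eqref{zexp} over the dyadic sizes of $k$, and use \eqref{vb} for small $k$. This gives
\begin{equation}\label{y}
y-u=O_1(N^{-1}),\qquad y_k-u_k=\one_{|k|\geq N/100}B(u,u)_k+O_2(N^{-2}).
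\end{equation}
By Lemma \ref{lem:three}, $\zeta_n-z_n=O_3(N^{-2})$. For $0<|n|<N_*$ we put $\zeta_n=(u-cv^2)_n$, now with $\lambda=N_*$, and we put $\zeta_0=[u]$. Lemma \ref{lem:v} also holds for $\lambda=N=N_*$, and it proves Lemma \ref{lem:nf} for these low frequencies.

\textbf{Paired terms.} We have
\[
\big((1+\psi)\cT^p\big)_n=\sum_kr(n,k)u_ku_{-k}\,(u+\psi u)_n+\sum_{l,k}\big(r(l,k)-r(n,k)\big)\psi_{n-l}u_lu_ku_{-k}.
\]
The sum multiplying $(u+\psi u)_n$ is $O_0(N)$. So by \eqref{zexp} and Lemma \ref{lem:res}, the first term equals
\[
i\big(c_0n\|u\|_{L^2}^2+\Omega_n(u)\big)\zeta_n+O_3(N^{-1}).
\]
In the second term, $r(l,k)-r(n,k)=O(|n-l|)$ unless $l\neq0$ and $k\in\{\pm l,\pm n\}$. Outside of that case the symbol is $O(N^{-1})$. In that case it is $O(|n-l|^{-1})$, where $n-l$ is an input, and $|\Phi_4|=|\Phi_2(l,n-l)|\gtrsim N_1^4$. So it is harmless by (H1).

\textbf{Unpaired terms.} By \eqref{y},
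\[
\cT^u_n=\cC(y,y,y)_n-3\,\cC\big(\one_{|D|\geq N/100}B(u,u),u,u\big)_n+O_4(N^{-1}).
\]
Since $n^3-n_1^3-n_2^3-n_3^3=3j_1j_2j_3=O(N^{-2}|\Phi_3|)$, we also have
\[
\cD\cB(y,y,y)_n=-\cC(y,y,y)_n+3\cB(\cD y,y,y)_n+O_3(N^{-1}).
\]
By \eqref{low} and Lemma \ref{lem:z},
\[
\cD y=\one_{|D|<N/100}\widetilde X(u,u)+\mathcal E,\qquad\mathcal E_k=O_3(N+|k|).
\]
The contribution of $\mathcal E$ is $\cR^1$. In the contribution of $\widetilde X$, Lemma \ref{lem:three} gives $|\Phi_3|\gtrsim N^4$, so the symbol is $O(1)$. By \eqref{y}, we may there replace the other two factors $y$ by $u$, at a cost of $O_4(N^{-1})$.

Thus $\cC(y,y,y)$ cancels. What remains is a quartic term with symbol $Q_1+Q_2+Q_3+P$. Writing $n_{12}=n_1+n_2$, and setting $C=0$ on paired triples from now on,
\begin{gather*}
Q_1=\frac{\gamma\one_{n_4\neq0}}{5nn_4}C(n_1,n_2,n_3),\qquad Q_2=-3C(n_{12},n_3,n_4)B(n_1,n_2)\one_{|n_{12}|\geq N/100},\\
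Q_3=\frac{3C(n_{12},n_3,n_4)}{i\Phi_3(n_{12},n_3,n_4)}\widetilde X(n_1,n_2)\one_{|n_{12}|<N/100}.
\end{gather*}

\subsection{The Quartic Symbol}\label{sec:quartic}
Let $A$ be four times the symmetrization of $Q_1+Q_2+Q_3+P$.

\begin{lemma}\label{lem:quartic}
The symbol $A$ is harmless outside of Case IV of Proposition \ref{prop:five}. In Case IV it is, up to a harmless symbol,
\begin{equation}\label{critical}
\frac{2i\delta c_0n}{5\varsigma},\qquad\varsigma=\tfrac12(n_1^2+n_2^2+n_3^2).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:three} and \eqref{P}, each of $Q_1,Q_2,Q_3,P$ is
\[
O\Big(N^{-1}+\sum_{i=1}^4\big(\jb{n_i}^{-1}+\jb{n-n_i}^{-1}\big)\Big).
\]
By (H1), we may therefore assume that $|\Phi_4|\leq\kappa'N_1^4$.

For $1\leq p<q\leq4$, let $C_{pq}$ be the value of $C$ at the triple obtained by merging $n_p$ and $n_q$. Let $C_{0q}$ be its value at the three inputs other than $n_q$. For $0\leq p<q\leq 4$ with $n_pn_q(n_p+n_q)\neq0$, put
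\[
A_{pq}=-\frac{\gamma C_{pq}}{5n_pn_q}+\one_{p\geq1}\frac{2\delta C_{pq}}{5\sigma(n_p,n_q)}.
\]
Put $A_{pq}=0$ otherwise, and let $\Sigma=\sum_{p<q}A_{pq}$. We regard $C_{pq}$ and $A_{pq}$ as symmetric in their indices.

We claim that $Q_1+Q_2+Q_3$ contributes $\Sigma$ to $A$, up to a harmless error. For $Q_1$ and $Q_2$ this is the definition, up to $O(N^{-1})$. Consider $Q_3$, for a pair with $n_1n_2n_{12}\neq0$, and abbreviate $\Phi_2=\Phi_2(n_1,n_2)$ and $\Phi_3=\Phi_3(n_{12},n_3,n_4)$. Then $\Phi_2+\Phi_3=\Phi_4$. One of the two is $\gtrsim N_1^4$, by \eqref{factor} and Lemma \ref{lem:three}, so $|\Phi_2|\sim|\Phi_3|\gtrsim N_1^4$. The contribution of this pair is
\[
2C_{12}\frac{\Phi_2}{\Phi_3}(B-B_\lambda)=A_{12}+2C_{12}B\frac{\Phi_4}{\Phi_3}+O(N^{-1}).
\]
If $\max(|n_1|,|n_2|)\geq N$, then $C_{12}B=O(N^{-1})$. Otherwise $N^4\lesssim|\Phi_2|\lesssim N^3|n_1n_2|$, so $C_{12}B=O(1)$, and $|\Phi_3|\gtrsim N_1^4\min(N,|n-n_3|,|n-n_4|)$. By (H2) the claim follows.

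Next, $x\mapsto\lambda x/(\lambda^2+x^2)$ is odd and has derivative $O(N^{-1})$. With $k=\min_{r\leq3}|n_r|$ and $K=\max_{r\leq3}|n_r|$, \eqref{P} therefore gives
\[
|P|\lesssim N^{-1}+\min\big(|j|^{-1},\,kN^{-1}|j|^{-1}\big).
\]
So $P=O(N^{-1})$ unless $|j|\ll N$ and $|j|\ll\kappa^4k$. Under these conditions $|n_1^5+n_2^5+n_3^5|\sim K^4k$ and $|n^5-n_4^5|\sim N^4|j|$. If $K\geq\kappa N$, this contradicts $|\Phi_4|\leq\kappa'N_1^4$. Hence $P$ matters only in Case IV, and only with $n_4$ as the large input.

We now estimate $\Sigma$. Whenever $|n_p|,|n_q|\gtrsim N$, we have $A_{pq}=O(N^{-1})$. This settles Case II. The second summand of $A_{pq}$ is $O(N^{-1})$ as soon as one of $|n_p|,|n_q|$ is $\gtrsim N$. Also, for an input $n_q$, the triples defining $C_{pq}$ and $C_{0q}$ differ by $n_q$ in one entry. So by Lemma \ref{lem:z},
\begin{equation}\label{lip}
C_{pq}-C_{0q}=O(|n_q|),
\end{equation}
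provided that both triples are unpaired and have the same vanishing entries.

\textbf{Case I.} A merger that leaves the pair $\pm N_1$ intact produces a paired triple. So only mergers of $\pm N_1$ with one of the other three frequencies $n_q\neq0$ contribute, and we may assume that $|n_q|<N/10$. The description of Case I shows that the two triples involved are unpaired and have the same vanishing entries. Their values of $C$ therefore differ by $O(|n_q|)$, as in \eqref{lip}. The two terms carry opposite factors $\pm(N_1n_q)^{-1}$, so their sum is $O(N^{-1})$.

\textbf{Case III.} By \eqref{lip},
\[
\Sigma=-\frac{\gamma C_{04}}{5n_4}\sum_{i=0}^3\frac1{n_i}+O(N^{-1})=O(N^{-1}).
\]

\textbf{Case IV.} Recall that $N^4|j|\sim K^4k$, so $|j|\ll k$ and $K\gtrsim N^{4/5}$. We have $A_{04}=O(N^{-1})$. Since $n_0^{-1}+n_4^{-1}=O(|j|N^{-2})$, \eqref{lip} gives $A_{0r}+A_{r4}=O(N^{-1})$ for $r=1,2,3$.

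Let $C_\star=C^\circ(n,0,0)$ and $f(x)=C^\circ(n,x,-x)-C_\star$. The function $f$ is even, so $|f(x)|+K|f'(x)|\lesssim K^2/N$ for $|x|\leq K$. For $\{p,q,r\}=\{1,2,3\}$ we have
\[
C_{pq}=C_\star+f(n_r)+O(|j|),\qquad\sigma(n_p,n_q)=\varsigma+O(K|j|).
\]
Since $xf(x)$ is odd and $|n_1+n_2|\lesssim k$, we get $\sum_rn_rf(n_r)=O(kK^2/N)$. Summing over the three pairs,
\[
\sum\frac{C_{pq}}{n_pn_q}=\frac{\sum n_rC_{pq}}{n_1n_2n_3}=O\Big(\frac{N|j|+kK^2/N}{K^2k}\Big)=O(N^{-1}).
\]
It follows that
\[
\Sigma=\frac{6\delta C_\star}{5\varsigma}+O(N^{-1}).
\]

To evaluate $P$, write $\lambda x/(\lambda^2+x^2)=x/\lambda-x^3/\lambda^3+f_1(x)$. Here $f_1$ is odd, and $|f_1'|\lesssim K^4N^{-5}$ for $|x|\leq K$. Since $\sum_rn_r^3=3n_1n_2n_3+O(K^2|j|)$, we obtain
\[
P=-\frac{2c\delta\mu}{\lambda^3}\,\frac{n_1n_2n_3}{j}+O(N^{-1}).
\]
By \eqref{factor}, $\Phi_4=5n^4j-5n_1n_2n_3\varsigma+O(N^3j^2+K^4|j|)$. Therefore
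\[
P=-\frac{2c\delta\mu\nu^4}{\lambda^3\varsigma}+O\Big(\frac1N+\frac{|\Phi_4|}{N^3K^2|j|}\Big)=\frac{2\delta}{5\varsigma}\,\frac{\gamma c\nu^3}{\lambda^2}+O\Big(\frac1N+\frac{|\Phi_4|}{N^4|j|}\Big).
\]
The error is harmless by (H2). Adding $\Sigma$ and using \eqref{Cstar} gives \eqref{critical}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nf}]
The harmless quartic terms split as $O_4(N^{-1})+\cR^2$. Let $\cR^3$ be the contribution of \eqref{critical}. In Case IV we have $\prod_i\jb{n_i}\sim NK^2k\gtrsim N^5K^{-2}$ and $K\gtrsim N^{4/5}$. Hence
\[
NK^{-2}\prod_i\jb{n_i}^{-r}\lesssim N^{1-5r}K^{-2+2r}\lesssim N^{-(3+17r)/5}.
\]
Finally, $\zeta$ commutes with translations, so $d\zeta_n(u)u_x=in\zeta_n$. Passing from $\cV$ to $\widetilde\cV$ therefore removes the term $ic_0n\|u\|_{L^2}^2\zeta_n$. Reality is preserved because $n\mapsto-n$ conjugates $\nu$, $\lambda$ and $\mu$.
\end{proof}

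\section{Duhamel Estimates \& Proof of Well-posedness}\label{sec:duh}

\begin{lemma}[Boundary Terms]\label{lem:F}
For $u\in\mathbb B^0_R$,
\[
\|\jb DF^\sharp(u)\|_{\cA}\lesssim1,\qquad\|F^\sharp(u)\|_{\cY}\lesssim\eta+N_*^{-1/4}.
\]
\end{lemma}
\begin{proof}
Put $\bw=\jb D^{-1}u$, and fix $R'\sim R$ with $\|\bw\|_\cW\leq R'/2$ on $\mathbb B^0_R$. By \eqref{ric} and \eqref{z},
\begin{gather*}
v^\sharp\preceq C\big(\bw+N^{-1}(v^\sharp)^2\big),\qquad W^\sharp\preceq CN^{-1}\big(\bw+(v^\sharp)^2\big),\\
z_n-u_n=-c(v^2)_n+\nu(\nu+\lambda)\mu^{-1}(e^{\mu W}-1-\mu W)_n .
\end{gather*}
Regard $\bw$ as a scalar variable. The corresponding power series are then bounded on the disc of radius $R'$, uniformly for large $N$. Hence the majorants of $z-u$, of $v^2$ and of $y-u$ are all
\[
\preceq\rho:=C\sum_{k\geq2}(\bw/R')^k .
\]
By the Leibniz rule, $\|\jb D\rho\|_{\cA\cap L^2}\lesssim1$.

For a product of $k$ functions, we have
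\begin{equation}\label{mod}
\Lambda(\tau,n)^{1/2}\lesssim\sum_i\Lambda(\tau_i,n_i)^{1/2}+k^CN_1^2\jb{N_3}^{1/2}.
\end{equation}
The sum on the right contributes $O(\|u\|_\cM)$ to $\|\rho\|_\cM$, and $O(N_*^{-1}\|u\|_\cM)$ on frequencies $|n|\geq N_*$. For the last term, let $a_1\geq\dots\geq a_k$ be the rearrangement of the $\jb{n_i}$, and put $a=\min(\jb n,a_2)$. Then
\[
\frac{N_1^2\jb{N_3}^{1/2}}{\jb n\,a_1\cdots a_k}\lesssim k^C\,\frac{\max(a,a_3)^{1/2}}{a}\prod_{i\geq3}a_i^{-1},
\]
where $a_3=1$ if $k=2$. If $a_3\leq a$, we use $\|u^2\bw^{k-2}\|_{L^2}\leq\|u\|_{L^4}^2\|\bw\|_\cW^{k-2}$. Otherwise $a=\jb n$, and we use $\|\jb D^{-1}(u^3\bw^{k-3})\|_{L^2}\lesssim\|u^3\|_{L^2_tL^1_x}\|\bw\|_\cW^{k-3}$ together with
\begin{equation}\label{cube}
\|u^3\|_{L^2_tL^1_x}\leq\|u\|_{L^4}^2\|u\|_{L^\infty_tL^2_x}\lesssim1 .
\end{equation}
So the last term of \eqref{mod} contributes $O(1)$. Since $\eta\|u\|_\cM\lesssim1$, this proves both bounds for $z-u$ on $|n|\geq N_*$.

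For $|n|<N_*$, two of the factors $\bw$ in each term of $(v^2)^\sharp$ can be replaced by $(N_*+|D|)^{-1}u$, which has $\cW$ norm $O(N_*^{-1/2})$. This gives the required small factor in all of the estimates above except that for the last term of \eqref{mod}, which is multiplied by $\eta$.

Finally, $\cB$ has symbol $O(NN_1^{-3}|j_aj_b|^{-1})$, and $y^\sharp\preceq u+\rho$. By \eqref{conv}, $\jb D^2\cB(y,y,y)$ is bounded in $\cA\cap L^2$. By \eqref{conv} and \eqref{mod}, its $\cM$ norm without the factor $\jb D^2$ is $O(1+N_*^{-2}\|u\|_\cM)$.
\end{proof}

From now on constants may also depend on $\eta$ and $N_*$.

\begin{lemma}[Main Terms]\label{lem:R}
The following bounds hold uniformly for admissible $\omega$.
\begin{itemize}
\item[I)] For $u\in\mathbb B^0_R$ and every $n$,
\[
\|e^{-it\omega_n}\cR^\sharp_n(u)\|_{H^{-b'}_t}\lesssim\jb n^{-1}+|\delta c_0|\jb n^{-3/5}.
\]
\item[II)] Let $0<s\leq1/2$, with $s>1/11$ if $\delta c_0\neq0$, and let $\epsilon$ be small in terms of $s$. Then $\|\cR^\sharp(u)\|_{X^{1-s,-b'}_\omega}\lesssim1$ for $u\in\mathbb B^s_R$.
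\end{itemize}
\end{lemma}
\begin{proof}
We pair with $\phi$, where $\widehat\phi\geq0$ and $\|\phi\|_{X^{0,b'}_\omega}\leq1$. In I we take $\phi=\varphi(t)e^{inx}$. Then $\|\varphi\|_{L^2}+\|\varphi u\|_{L^4}\lesssim1$, by \eqref{L4} applied to $e^{-it\omega_n}\varphi$. In II we take $\phi$ supported in a dyadic block $|n|\sim N$. Then $\|\phi\|_{L^2\cap L^6}\lesssim N^{7\epsilon}$ and $\|u\|_{L^6}\lesssim1$, by \eqref{L6}. Except for $\cR^3$, we will bound each pairing by $N^{-1}$ in I and by $N^{-1+7\epsilon}$ in II. The latter suffices if $7\epsilon<s$.

\textbf{The terms $O_4(N^{-1})$ and the low frequencies.} It is enough to bound $\iint|\phi|(|u|+|u|^4)$. In I we use $\|\varphi\|_{L^2}\|u\|_{L^2}+\|\varphi u\|_{L^4}\|u\|_{L^4}^3$. In II we use $\|\phi\|_{L^2}\|u\|_{L^2}+\|\phi\|_{L^3}\|u\|_{L^6}^4$.

\textbf{The term $\cR^3$.} It is majorized by $C|\delta c_0|N^{-(3+17r)/5}(\jb D^ru)^4$, so the preceding estimates apply. In I we take $r=0$. In II we take $r=s-\epsilon$. After multiplication by $N^{1-s}$, the exponent of $N$ is $\frac25-\frac{22}5s+O(\epsilon)$, which is negative when $s>1/11$.

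\textbf{The term $\cR^1$.} Consider the part of $\mathcal E$ with $N+|k|\sim M$. By \eqref{cube}, its majorant has norm $O(M)$ in $\ell^\infty_kL^2_t$. In II it also has norm $O(M)$ in $\ell^2_kL^2_t$. The symbol of $\cB$ is $O(NM^{-3}|j_aj_b|^{-1})$, and $\|y^\sharp\|_\cA\lesssim1$. Young's inequality in $\tau$ and \eqref{conv} give the bound $NM^{-2}$ in $\ell^q_nL^2_t$, with $q=\infty$ in I and $q=2$ in II. Summing over dyadic $M\gtrsim N$ gives $N^{-1}$.

\textbf{The term $\cR^2$.} By symmetry, we replace the sum in $m_*$ by $\jb\xi^{-1}$, where $\xi=n_4$ or $\xi=n-n_4$. Since $|\Phi_4|\geq C_1N_1^3$, we have $|\Phi_4|\lesssim\Lambda$ at the output or at one of the inputs. Below, $w$ denotes a function bounded in $\cW$.

Suppose this happens at the output. Then $|\Phi_4|^{1/2}N_1^{-1}\lesssim\jb{\tau-\omega_n}^{b'}\jb{n_1}^{-3/4}$. It remains to bound $u^2w$ and $u\jb D^{-1}(u^2w)$ in $L^2_{t,x}$. Both bounds follow from $u\in L^4\cap L^\infty_tL^2_x$.

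Suppose it happens at the input $n_i$. Define $f\in L^2_{t,x}$ by $\widehat f=\jb n^{-1}\Lambda^{1/2}\widehat u$. Then the factor $|\Phi_4|^{1/2}N_1^{-1}$ turns the $i$th input into $f$, with a factor $\jb{n_i}/N_1$ to spare. If $i=4$ and $\xi=n_4$, we use this spare factor to move $\jb\xi^{-1}$ to another input. We are left with $N^{-1}$ times one of
\[
\iint\overline\phi\,fu^2w,\qquad\iint\jb D^{-1}(\overline\phi u)\,fu^2,\qquad\iint\jb D^{-1}(\overline\phi f)\,u^3 .
\]
Recall that $\jb D^{-1}$ maps $L^p_x$ to $L^\infty_x$ for $p>1$. In I, all three integrals are therefore
\[
\lesssim\|f\|_{L^2}\|\varphi u\|_{L^4}\|u\|_{L^4}\big(1+\|u\|_{L^\infty_tL^2_x}\big).
\]
In II, the first is handled by $\phi,u\in L^6$. For the second we use $\overline\phi u\in L^6_tL^{3/2}_x$ and $fu^2\in L^{6/5}_{t,x}$. For the third we use $\overline\phi f\in L^{3/2}_{t,x}$ and $u^3\in L^3_tL^{6/5}_x$, moving $\jb D^{-1}$ onto $u^3$.
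\end{proof}

Since $3/5>1/2$, part I bounds $\cR^\sharp$ in $X^{0,-b'}_\omega$ for all coefficients. Lemma \ref{lem:maj} then gives Lipschitz bounds for $\cR:\cU^s\to X^{s,-b'}_\omega$, as well as weighted bounds that are linear in the weighted norm.

\subsection{Proof of Theorems \ref{thm:general}, \ref{thm:sk} and the first part of Theorem \ref{thm:ham}}
We first work at a base exponent $s\leq1/2$ allowed by the theorem in question, with $s=0$ for Theorem \ref{thm:ham}. Fix $R_0$ and a weight $\fm$. Choose $C_0$ so that
\[
\omega_n=n^5+\gamma[g]n^3+\Omega_n(g)
\]
is admissible whenever $\|g\|_{H^s}\leq R_0$. This choice is independent of $N_*$. Let $R_1$ be a large multiple of $R_0$, and let $R$ be a large multiple of $R_1$.

\textbf{Inverting the gauge.} By Lemmas \ref{lem:maj} and \ref{lem:F}, we can choose $\eta$ and $N_*$ so that $F$ has a small Lipschitz constant on the ball of radius $R/4$ in $\cU^s$ and in $\cU$. For $\|\zeta\|_{\cU^s}\leq R_1$, the equation $u+F(u)=\zeta$ then has a unique solution $u=\Psi(\zeta)$ of norm at most $2R_1$, and $\Psi$ is Lipschitz. By Lemma \ref{lem:maj}, the Picard iterates converge in the weighted norm too, and $\|\fm u\|_{\cU^s}\leq2\|\fm\zeta\|_{\cU^s}$.

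We may also apply the estimates to $\chi(t)e^{t\dx^5}f$ and evaluate at $t=0$. This shows that $f\mapsto f+F(f)$ is a diffeomorphism on an $L^2$ ball containing all the values $u(t)$. It is continuous on $H^s$ and obeys the same weighted bound.

\textbf{The contraction.} Let $\zeta$ be real with $\|\zeta\|_{X^{s,b}_\omega}\leq R_1$, and put $u=\Psi(\zeta)$. Define
\begin{gather*}
\Delta_k(t)=2\operatorname{Re}\int_0^t\overline{\zeta_k}\,\cR_k(u)\,dt'+\big(|u_k|^2-|\zeta_k|^2\big)\Big|_0^t,\\
d_n(t)=\one_{|n|\geq N_*}\,n\sum_{k\neq0}\theta_n(k)\Delta_k(t),\\
\Gamma_g\zeta=\chi(t)e^{it\omega}(g+F(g))+\chi(t/T)\int_0^te^{i(t-t')\omega}\big(i\,d\,\zeta+\cR(u)\big)\,dt',
\end{gather*}
where $d$ acts as a Fourier multiplier. Multiplication by $\one_{[0,t]}$ is bounded on $H^{b'}$, uniformly in $t$. Hence
\[
|\Delta_k(t)|\lesssim\|e^{-it\omega_k}\zeta_k\|_{H^b}\|e^{-it\omega_k}\cR_k(u)\|_{H^{-b'}}+\|F_k(u)\|_{L^\infty_t}\big(\|u_k\|_{L^\infty_t}+\|\zeta_k\|_{L^\infty_t}\big).
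\]
We claim that
\begin{equation}\label{drift}
\sup_{n,t}|d_n(t)|\lesssim1 .
\end{equation}
If $\delta=0$, then by \eqref{theta} only $k=\pm n$ contribute to $d_n$, and Lemmas \ref{lem:F} and \ref{lem:R}(I) give $\sup_k|k||\Delta_k|\lesssim1$. For Theorems \ref{thm:general} and \ref{thm:sk} we use instead that $|n\theta_n(k)|\lesssim|k|$ for $k\neq0$. Cauchy--Schwarz and Lemmas \ref{lem:F} and \ref{lem:R}(II) give $\sum_k|k||\Delta_k|\lesssim1$. This proves \eqref{drift}. By Lemma \ref{lem:maj}, the same estimates show that $\zeta\mapsto d$ is Lipschitz into $L^\infty_t\ell^\infty_n$.

Thus $\zeta\mapsto i\,d\,\zeta+\cR(u)$ is bounded and Lipschitz from our ball into $X^{s,-b'}_\omega$. By \eqref{linear}, $\Gamma_g$ is a contraction for some $T$ depending only on $s$, $R_0$ and $C_\fm$. The weighted bounds are linear in the weighted norm, so after decreasing $T$ the fixed point satisfies
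\begin{equation}\label{tame}
\|\fm u\|_{C_tH^s_x}\lesssim\|\fm g\|_{H^s}.
\end{equation}
We choose the parameters so that \eqref{tame} also holds for the weight $\jb n^{20}$.

\textbf{Continuity.} In the variable $\xi=e^{-it\omega}\zeta$, the maps $\Gamma_g$ are uniform contractions on one fixed ball of $H^b_tH^s_x$. It is therefore enough to show that they depend continuously on $g$ for each fixed $\xi$.

Let $g^j\to g$ in $H^s$, so that $\omega^j_n\to\omega_n$ for each $n$. Then $e^{it\omega^j}\xi\to e^{it\omega}\xi$ in $\cU^s$. Indeed, each mode converges, and the tails are uniformly small in $X^{s,b}_{\omega^j}$ and in $X^{s,b}_\omega$. Hence $u^j\to u$ in $\cU^s$, and $\|\cR(u^j)-\cR(u)\|_{X^{s,-b'}_{\omega^j}}\to0$.

Next, $e^{-it\omega^j}\cR(u)\to e^{-it\omega}\cR(u)$ in $H^{-b'}_tH^s_x$. Again each mode converges, and the weighted form of Lemma \ref{lem:R}(I) controls the tails.

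Finally, $\Delta^j_k(t)\to\Delta_k(t)$ for each $k$ and $t$. The bounds used for \eqref{drift} then give $d^j_n(t)\to d_n(t)$ boundedly, so $d^j\xi\to d\xi$ in $L^2_tH^s_x$.

It follows that the fixed point $\xi$ depends continuously on $g$. Hence so does $u\in\cU^s\subset C_tH^s_x$.

\textbf{Smooth data.} Let $g$ be smooth, so that $u\in C_tH^{20}$ by \eqref{tame}. On $[-T,T]$ the fixed point satisfies
\[
\partial_t\zeta_n=i(\omega_n+d_n)\zeta_n+\cR_n(u),\qquad u(0)=g,\qquad[u]=[g].
\]
Since $\omega$ and $d$ are real, $\partial_t|\zeta_k|^2=2\operatorname{Re}\overline{\zeta_k}\cR_k$. Therefore $\Delta_k(t)=|u_k(t)|^2-|g_k|^2$, and
\[
\omega_n+d_n(t)=n^5+\gamma[u]n^3+\Omega_n(u(t)).
\]
By \eqref{nf}, $\partial_t\zeta=d\zeta(u)\widetilde\cV(u)$. Since $u\mapsto\zeta(u)$ is a diffeomorphism in $L^2$, we conclude that $u_t=\widetilde\cV(u)$.

Applying \eqref{transl} gives a solution of \eqref{eq}. By uniqueness in $C_tH^1$ \cite{KT}, it does not depend on the auxiliary parameters. Its $H^s$ norm is bounded on $[-T,T]$, so finitely many applications of \eqref{tame} with any power weight show that it is smooth there. This proves local well-posedness in $H^s$.

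\textbf{Higher regularity and global existence.} Let $s'>s$ and $g^j\to g$ in $H^{s'}$. Choose a weight $\fm'\to\infty$ with $C_{\fm'}\leq2$ and $\sup_j\|\fm'g^j\|_{H^{s'}}<\infty$. Apply \eqref{tame} with $\fm=\jb n^{s'-s}\fm'$. The solutions converge in $C_tH^s$ and have uniformly small tails in $H^{s'}$, so they converge in $C_tH^{s'}$. The time of existence depends only on $s$, $s'$ and the $H^s$ norm of the data. This proves Theorems \ref{thm:general} and \ref{thm:sk}.

When $\delta=0$ we have $s=0$, and the $L^2$ norm is conserved for smooth solutions and hence for their limits. Iterating the local result proves global well-posedness in $H^{s'}$ for all $s'\geq0$.\qed

\section{Ill-posedness below \texorpdfstring{$L^2$}{L2}}\label{sec:ill}
\begin{proof}[Proof of the second part of Theorem \ref{thm:ham}]
As in Molinet's work on the modified KdV \cite{Mo}, we use that the $L^2$ norm is not weakly continuous. Let $\delta=0$ and $c_0\neq0$, and fix the parameters of Section \ref{sec:duh} for $s=0$ and $R_0=2$. For $l>n\geq N_*$ put
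\[
g=2\cos nx,\qquad g^l=g+2\cos lx,
\]
and let $u$ and $u^l$ be the corresponding solutions of \eqref{eq}. By \eqref{theta}, $\omega_n$ is the same for $g$ and $g^l$. By Lemma \ref{lem:F}, Lemma \ref{lem:R}(I) and \eqref{drift}, the $n$th coefficient of each translated solution equals $e^{it\omega_n}+O(|t|+n^{-1})$, uniformly in $l$. Since $\|g\|_{L^2}^2=2$ and $\|g^l\|_{L^2}^2=4$, \eqref{transl} gives
\[
|u^l_n(t)-u_n(t)|=|e^{2ic_0nt}-1|+O(|t|+n^{-1}).
\]
For large $n$, this is at least $1$ at the time $t_n=\pi/(2|c_0|n)$, for every $l$.

On the other hand, if $s<0$ then $g^l\to g$ in $H^s$ as $l\to\infty$. So the solution map into $C([-t_n,t_n];H^s)$ is discontinuous at $g$. Since $t_n\to0$ and $\|g\|_{H^s}\to0$ as $n\to\infty$, the equation is not locally well-posed in $H^s$.
\end{proof}

\end{document}
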